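\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Prob}{\mathsf{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tY}{\widetilde Y}

\title{Optimal Detection for Arbitrary Alternatives\\ and the Threshold for a Hidden Trail}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies the minimax detection, in Gaussian noise, of a signal known to lie in an arbitrary set. The usual lower bound is an exponential moment of the overlap between two independent draws from a prior. We prove that, with the best prior, this bound locates the boundary for reliable detection within a factor $\sqrt2$ for every set, and that $\sqrt2$ cannot be lowered. Similar converses are obtained for covariance alternatives and for product alternatives with bounded likelihood ratios. We then show that the minimax threshold for detecting a directed path of length $m$ in the planar lattice is of exact order $(\log m\,\log\log m)^{-1/2}$. This closes a gap left by Arias-Castro, Cand\`es, Helgason and Zeitouni \cite{ACHZ}, and shows that neither of their two bounds is sharp.
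\end{abstract}

\section{Introduction}

Deciding whether noisy data contain a structured signal is a basic problem of high-dimensional statistics. Depending on the application, the signal may be a sparse vector, a submatrix, a community or a path. In each case one wants to know the smallest signal strength at which some test succeeds.

This boundary has been found for many particular structures. See, for example, \cite{ABDL,ACHZ,Baraud,BR,CMW,IS,Neykov,WWG}. The lower bounds almost always come from Ingster's second moment method, while the matching tests are designed case by case. When the two do not match, it has been unclear whether the fault lies with the test, the prior, or the method.

\subsection{Detection with a structured alternative}

We observe $Y=\theta+Z$ with $Z\sim N(0,I_p)$, and test $\theta=0$ against $\theta\in T$ for a given set $T\subset\RR^p$. The minimax risk is
\begin{equation}\label{eq:risk}
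R(T)=\inf_\phi\Big\{\E_0\phi+\sup_{\theta\in T}\E_\theta(1-\phi)\Big\},
\end{equation}
where $\phi$ ranges over randomized tests. Define the \emph{energy} of $T$ by
\begin{equation}\label{eq:energy}
\cE(T)=\inf_\pi\E\exp\ip{\theta}{\theta'},
\end{equation}
where $\theta,\theta'$ are independent draws from a finitely supported prior $\pi$ on $T$. The second moment method says that detection is hard when the energy is small.

Our goal is twofold. First, we ask what determines the detection boundary of a general set. Addario-Berry, Broutin, Devroye and Lugosi \cite{ABDL} raised this question for indicator vectors of a class of subsets. Their bounds match for a number of classes but not in general.

Second, we consider the trail problem of \cite{ACHZ}. A \emph{trail} is a map $\gamma:\{0,\dots,m-1\}\to\mathbb Z$ with $\gamma(0)=0$ and increments $\pm1$. We identify it with the set of lattice points $(t,\gamma(t))$. One observation is made at each point that some trail visits. Under the alternative, the mean is $\mu$ on an unknown trail and zero elsewhere. Thus $T=\mu\Gamma_m$, where $\Gamma_m$ is the set of indicator vectors of trails. It was proved in \cite{ACHZ} that
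\begin{equation}\label{eq:old}
R(\mu\Gamma_m)\to0\ \text{ if }\ \mu\gg\frac1{\sqrt{\log m}},\qquad
R(\mu\Gamma_m)\to1\ \text{ if }\ \mu\ll\frac1{\log m\,\sqrt{\log\log m}},
\end{equation}
and the gap was left open. Chatterjee and Zeitouni \cite{CZ} obtained the same bounds when the starting point is unknown. We know of no later improvement of either bound.

\subsection{Main contributions}

An instructive example is the lower bound of Cai, Ma and Wu \cite{CMW} for detecting a sparse spike in a covariance matrix. The bound in \cite{BR} was loose by a polynomial factor at moderate sparsity. The authors of \cite{CMW} kept the second moment method and changed the prior. They randomized the signs of the spike, and then controlled the exponential moment of the overlap up to the correct scale.

We prove that a change of prior is always enough. For every set $T$ and every $b>\sqrt2$,
\begin{equation}\label{eq:main}
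R(T)\ge\frac1{1+\cE(T)}\qquad\text{and}\qquad R(bT)\le\cE(T)^{-(1-2/b^2)}.
\end{equation}
The first inequality is classical, and the second is our converse. No convexity, symmetry or asymptotics is needed. For the symmetric classes of \cite{ABDL}, it follows that the critical signal strength is the inverse square root of the exponential Orlicz norm of the overlap, up to absolute constants.

The converse reduces a detection problem, in both directions, to the study of overlaps. We carry out this study for trails. Put
\[
\ell_m=\log m\,\log\log m .
\]
We show that under every prior the overlap of two trails has an exponential tail of scale at least $c\,\ell_m$, and we construct a prior for which the scale is at most $C\ell_m$. Consequently, the minimax detection threshold satisfies
\begin{equation}\label{eq:trailrate}
\mu_m^*\asymp\frac1{\sqrt{\log m\,\log\log m}} .
\end{equation}

We also obtain converses for the covariance model used in \cite{CMW}, with an arbitrary alternative, and for product models with bounded likelihood ratios. The latter include planted subgraph detection and goodness-of-fit testing.

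\subsection{Other related work}

Minimax separation rates are known for ellipsoids and related bodies \cite{Baraud,IS}, for cones \cite{WWG}, and for quadratically convex orthosymmetric sets \cite{Neykov}. Arbitrary planted subgraphs are studied in \cite{EH}. A gap of $\sqrt2$ between a second moment bound and the true threshold has been seen in particular spiked models \cite{BMVVX,PWBM}, and truncation is often used to sharpen the bound. We are not aware of an earlier converse that holds for all alternatives. The statement resembles the capacity criteria of probability theory, such as that of Lyons \cite{Lyons} for percolation on trees.

The analytic tool behind \eqref{eq:main} is the reverse hypercontractive inequality of Borell \cite{Borell}. Mossel, Oleszkiewicz and Sen \cite{MOS} extended it to general product spaces. Liu, van Handel and Verd\'u \cite{LvHV} used it to smooth tests in proofs of strong converses.

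The lower bound in \eqref{eq:old} uses the unpredictable paths of Benjamini, Pemantle and Peres \cite{BPP}, in the form given by H\"aggstr\"om and Mossel \cite{HM}. Their predictability profile is essentially optimal \cite{Hoffman}. Our prior contains a field of the type used in \cite{HM}, but our analysis treats all meeting times jointly and does not use the profile.

\subsection{Organization}

Section~\ref{sec:proc} sets the notation and describes the test. Section~\ref{sec:upper} bounds its risk and gives the upper bound for trails. Section~\ref{sec:lower} contains the lower bounds and the resulting detection boundaries. Covariance and product alternatives are treated in Section~\ref{sec:ext}. Section~\ref{sec:disc} discusses computation and open questions, and Section~\ref{sec:proofs} contains the proofs.

\section{Testing Procedure}\label{sec:proc}

\paragraph{Notation}
We write $c,C$ for positive absolute constants that may change from line to line. For two trails, $N=|\gamma\cap\gamma'|$ is the number of common points, including the origin.

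Consider any null law $Q$ and alternatives $P_\theta$ with $L_\theta=dP_\theta/dQ\in L^2(Q)$. The risk $R$ is defined as in \eqref{eq:risk}, and the energy is
\[
\cE=\inf\big\{\E_QL^2:\ L\text{ is a convex combination of the }L_\theta\big\}\ \ge1 .
\]
In the Gaussian model $L_\theta(y)=\exp(\ip y\theta-\|\theta\|^2/2)$ and $\E_QL_\theta L_{\theta'}=e^{\ip\theta{\theta'}}$, so this agrees with \eqref{eq:energy}.

\paragraph{The test}
Fix $b>\sqrt2$ and suppose that the alternative is $bT$. Let $f$ be the element of smallest norm in the closed convex hull of $\{L_\theta:\theta\in T\}$ in $L^2(Q)$. With an independent $Z'\sim N(0,I_p)$, put
\[
\tY=b^{-1}Y+\sqrt{1-b^{-2}}\,Z',\qquad
\Lambda(Y)=\frac{\E[f(\tY)^2\mid Y]}{\cE(T)} .
\]
With $\alpha=2/b^2$, reject the null with probability
\begin{equation}\label{eq:test}
\phi(Y)=\min\big\{1,\ (1-\alpha)\,\cE(T)^{-(1-\alpha)}\Lambda(Y)\big\}.
\end{equation}
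If the infimum in \eqref{eq:energy} is attained by $\pi$, then
\[
\Lambda(y)=\cE(T)^{-1}\,\E_{\pi\otimes\pi}\big[e^{\ip\theta{\theta'}}L_{(\theta+\theta')/b}(y)\big].
\]
So $\Lambda$ is the likelihood ratio for a scaled sum of two copies of the signal, coupled through their overlap.

\section{Minimax Upper Bounds}\label{sec:upper}

We begin with an arbitrary alternative.

\begin{theorem}\label{thm:main}
For every nonempty $T\subset\RR^p$ and every $b>\sqrt2$, the test \eqref{eq:test} satisfies
\[
\E_0\phi+\sup_{\theta\in bT}\E_\theta(1-\phi)\le\cE(T)^{-(1-2/b^2)} .
\]
In particular, $R(2T)\le\cE(T)^{-1/2}$.
\end{theorem}

\begin{remark}
The constant $\sqrt2$ is the best possible. For $T=\mu\{e_1,\dots,e_p\}$ the energy is $1+(e^{\mu^2}-1)/p$, which diverges when $\mu\ge(1+\epsilon)\sqrt{\log p}$. The risk tends to one when $\mu\le(1-\epsilon)\sqrt{2\log p}$ \cite{IS}.
\end{remark}

The next result improves the first half of \eqref{eq:old}.

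\begin{theorem}\label{thm:trailup}
There are absolute constants $C,m_0$ such that $R(\mu\Gamma_m)\le1/m$ whenever $m\ge m_0$ and $\mu\ge C\ell_m^{-1/2}$.
\end{theorem}

By Theorem~\ref{thm:main}, it suffices to show that no prior on trails has a small overlap.

\begin{lemma}\label{lem:large}
There is an absolute constant $c_1>0$ such that, for large $m$ and $r=\lfloor\log_2(m-1)\rfloor$, two independent trails from any prior satisfy
\[
\E\binom N{r+1}\ge\frac{(c_1\ell_m)^r}{25\,m^4}.
\]
\end{lemma}

The reason is that every trail has a long stretch on which its slope is nearly as large as it can be at all finer scales. On that stretch the trail is unusually straight. The proof does not use the starting point, so Theorem~\ref{thm:trailup} also holds, with other constants, when the start is unknown among $O(m)$ sites.

\section{Minimax Lower Bounds and Optimal Detection Boundaries}\label{sec:lower}

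\subsection{Detection boundary for arbitrary alternatives}

The following bound is standard \cite{IS}.

\begin{prop}\label{prop:lower}
In any model, $R\ge\max\big\{1-\frac12\sqrt{\cE-1},\ (1+\cE)^{-1}\big\}$.
\end{prop}

Together with Theorem~\ref{thm:main}, it gives the following implications along any sequence of sets and for any fixed $b>\sqrt2$:
\[
R(T)\to0\ \Rightarrow\ \cE(T)\to\infty\ \Rightarrow\ R(bT)\to0,\qquad
R(bT)\to1\ \Rightarrow\ \cE(T)\to1\ \Rightarrow\ R(T)\to1 .
\]
There is also a non-asymptotic form. Let
\[
\lambda^*(T)=\inf\{\lambda>0:R(\lambda T)\le\tfrac12\},\qquad
\lambda_\circ(T)=\inf\{\lambda>0:\cE(\lambda T)\ge2\}.
\]

\begin{theorem}\label{thm:boundary}
\begin{enumerate}
\item[(i)] For every nonempty $T\subset\RR^p$, we have $\lambda_\circ(T)\le\lambda^*(T)\le2\sqrt3\,\lambda_\circ(T)$.
\item[(ii)] Let $T$ consist of the indicator vectors of a class $\mathcal C$ of subsets of $\{1,\dots,p\}$. Suppose that, for $S'$ uniform on $\mathcal C$, the law of $|S\cap S'|$ is the same for all $S\in\mathcal C$. Then
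\[
\lambda_\circ(T)^{-2}=\inf\big\{u>0:\E\,e^{|S\cap S'|/u}\le2\big\}.
\]
\item[(iii)] Let $\Theta\subset\RR^p$ be star-shaped about the origin, and let $T_\epsilon=\{\theta\in\Theta:\|\theta\|\ge\epsilon\}$. The minimax separation $\epsilon^*=\inf\{\epsilon>0:R(T_\epsilon)\le\frac12\}$ satisfies
\[
\epsilon_\circ\le\epsilon^*\le2\sqrt3\,\epsilon_\circ,\qquad\text{where }\ \epsilon_\circ=\inf\{\epsilon>0:\cE(T_\epsilon)\ge2\}.
\]
\end{enumerate}
\end{theorem}

In (iii), an empty alternative has risk zero and infinite energy. Part (iii) covers every convex set that contains the origin.

\subsection{Lower bound and minimax rate for trail detection}

\begin{theorem}\label{thm:traillow}
There are absolute constants $C,m_0$ such that $R(\mu\Gamma_m)\ge1-C\mu\sqrt{\ell_m}$ for all $m\ge m_0$ and $\mu>0$.
\end{theorem}

Theorems~\ref{thm:trailup} and~\ref{thm:traillow} give \eqref{eq:trailrate} with $\mu_m^*=\lambda^*(\Gamma_m)$. Every test is asymptotically powerless if $\mu\ll\ell_m^{-1/2}$, and the risk vanishes once $\mu$ exceeds a fixed multiple of $\ell_m^{-1/2}$.

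\subsection{A least favorable prior on trails}\label{sec:prior}

We build a random slope bounded by one and integrate it. Let $J=\lceil\log_2m\rceil$. For $a\in\{0,\frac13\}$, the \emph{grid} $a$ consists of the intervals
\[
2^j\big([0,1)+l+(-1)^ja\big),\qquad l\in\mathbb Z,\quad0\le j\le J .
\]
We call $j$ the \emph{level} of the interval. In each grid, an interval of level $j\ge1$ is the union of two intervals of level $j-1$, its children. Endpoints of level $j$ from the two grids are at least $2^j/3$ apart. This is the one-third trick of harmonic analysis.

The slope is made of three independent fields. For the first, attach independent variables $U_I$, uniform on $[-\frac12,\frac12]$, to the intervals of grid $0$. Put
\[
u(t)=\frac1J\sum_{j=0}^{J-1}U_{I_j(t)},
\]
where $I_j(t)$ is the interval of level $j$ that contains $t$.

The other two fields take values in the unit sphere $\mathbb S^2$, one for each grid. Fix $e\in\mathbb S^2$, and define $\vartheta\in(0,\pi/2)$ by $\sin^2\vartheta=1/J$. Set $\omega_I=e$ at level $J$. Given $\omega_I$, the two children of $I$ receive the vectors
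\[
\cos\vartheta\;\omega_I\pm\sin\vartheta\;\eta_I ,
\]
where $\eta_I$ is a fresh uniform unit vector orthogonal to $\omega_I$. Let $\omega^a(t)$ be the vector of the level-$0$ interval of grid $a$ that contains $t$. By induction, an interval $I$ of level $j$ in grid $a$ satisfies
\begin{equation}\label{eq:mean}
\frac1{|I|}\int_I\omega^a(t)\,dt=(\cos\vartheta)^j\omega_I,\qquad\text{and}\qquad(\cos\vartheta)^j\ge\tfrac12 .
\end{equation}

Finally, put
\[
v(t)=u(t)+\tfrac14\ip e{\omega^0(t)+\omega^{1/3}(t)},\qquad X(t)=\int_0^tv(s)\,ds .
\]
Let $\gamma(t)$ be the integer in $(X(t)-1,X(t)+1]$ with the parity of $t$. Since $|v|\le1$, the increments of $\gamma$ are odd and smaller than $3$ in absolute value. Also $\gamma(0)=0$, so $\gamma$ is a trail.

\begin{lemma}\label{lem:small}
There is an absolute constant $C_1$ such that, for large $m$, two independent trails from this prior satisfy
\[
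\E\binom{N-1}r\le(C_1\ell_m)^r\qquad\text{for all }r\ge1 .
\]
\end{lemma}

\begin{remark}
Lemma~\ref{lem:small} plays the role that the bound on the stopped random walk plays in \cite{CMW}. The field $u$ makes a meeting after a time gap $k$ have probability of order at most $J/k$. Summing over $k$ gives only $J^2$. The sphere fields keep the slope bounded, yet after $d$ refinements its density is at most of order $J/d$ from any starting state. This saves a factor $d$, and $\sum_{d\le J}J/d\asymp\ell_m$. The idea of bounding a martingale by orthogonal increments is familiar from complex Riesz products.
\end{remark}

\section{Detection of Covariances and Product Alternatives}\label{sec:ext}

The argument for Theorem~\ref{thm:main} extends to other models. Suppose first that we observe $n$ independent vectors from $N(0,I_p+M)$. We test $M=0$ against $M\in\mathcal M$, a set of symmetric matrices of spectral norm less than one. By the determinant formula in \cite{CMW}, the energy is
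\[
\cE_n(\mathcal M)=\inf_\pi\E\det(I_p-MM')^{-n/2},
\]
where $M,M'$ are independent draws from $\pi$.

\begin{prop}[Covariance alternatives]\label{prop:cov}
For every such $\mathcal M$,
\[
\frac1{1+\cE_n(\mathcal M)}\le R\le\cE_n(\mathcal M/7)^{-1/2}.
\]
\end{prop}

Next let $Q=\bigotimes_{i=1}^nQ_i$ and $P_\theta=\bigotimes_{i=1}^nP_{\theta,i}$, with $L_{\theta,i}=dP_{\theta,i}/dQ_i$. Define
\[
\chi_i(\theta,\theta')=\E_{Q_i}(L_{\theta,i}-1)(L_{\theta',i}-1),\qquad
\cE^{(t)}=\inf_\pi\E\prod_{i=1}^n\big(1+t\,\chi_i(\theta,\theta')\big).
\]

\begin{prop}[Product alternatives]\label{prop:prod}
Suppose that $L_{\theta,i}\le B$ for all $\theta$ and $i$. With $t=(B+1)^{-2}$,
\[
\frac1{1+\cE^{(1)}}\le R\le\big(\cE^{(t)}\big)^{-1/2}.
\]
In the i.i.d.\ case, let $n^*$ be the least $n$ with $R\le\frac12$, and let $n_\circ$ be the least $n$ with $\cE^{(1)}\ge2$. Then $n_\circ\le n^*\le\lceil3(B+1)^2n_\circ\rceil$.
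\end{prop}

For example, take a random graph with edge probability $q$. Under the alternative, this probability is raised to $q'\le Bq$ on an unknown copy of an arbitrary graph $H$. The uniform prior is optimal, as in Theorem~\ref{thm:boundary}(ii), and
\[
\cE^{(t)}=\E\Big(1+t\,\frac{(q'-q)^2}{q(1-q)}\Big)^{|H_1\cap H_2|},
\]
where $H_1,H_2$ are the edge sets of two independent uniform copies of $H$.

\section{Discussions}\label{sec:disc}

The proof of Theorem~\ref{thm:main} respects polynomial degree. Replace each $L_\theta$ by its projection onto polynomials of degree at most $D$. The energy becomes
\[
\inf_\pi\sum_{d\le D}\frac{\E\ip\theta{\theta'}^d}{d!},
\]
which is the squared norm of the low-degree likelihood ratio \cite{KWB}, minimized over priors. The proof goes through unchanged, and $\Lambda$ is a polynomial of degree at most $2D$. Since Lemma~\ref{lem:large} involves a moment of order $O(\log m)$, a statistic of degree $O(\log m)$ attains \eqref{eq:trailrate}. We do not show that it can be computed in polynomial time.

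We have not determined the constant in \eqref{eq:trailrate}. Theorem~\ref{thm:trailup} also relies on the paths being directed, whereas the upper bounds in \cite{ACHZ,CZ} allow undirected paths.

Some bound on the likelihood ratios is needed in Proposition~\ref{prop:prod}. A single alternative can have a huge $\chi^2$-divergence from the null and still be close to it in total variation. A characterization for unbounded ratios, or for composite null hypotheses, remains open.

\section{Proofs}\label{sec:proofs}

Section~\ref{sec:tech} collects three technical lemmas. The theorems are proved in Section~\ref{sec:mainproofs} and the propositions in Section~\ref{sec:props}. The two overlap estimates for trails come last.

\subsection{Technical Lemmas}\label{sec:tech}

For $s>0$, say that a pair $(Y,\tY)$ has property $\mathrm{RH}(s)$ if every measurable $g\ge0$ satisfies
\begin{equation}\label{eq:rh}
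\E\Big[\big(\E[g(\tY)\mid Y]\big)^{-s}\Big]\le\Big(\E\sqrt{g(\tY)}\Big)^{-2s}.
\end{equation}
Borell's inequality \cite{Borell} concerns jointly Gaussian standard vectors $Y,\tY$ with cross-covariance $\rho I$. It states that
\[
\|\E[g(\tY)\mid Y]\|_{q'}\ge\|g(\tY)\|_q\qquad\text{if }g\ge0,\ \ q'<q<1\ \text{ and }\ \rho^2\le\frac{1-q}{1-q'} .
\]
Taking $q=\frac12$ and $q'=-s$, such a pair has $\mathrm{RH}(s)$ when $\rho^2\le1/(2+2s)$. The property is preserved by invertible affine maps applied to $Y$ and to $\tY$ separately.

\begin{lemma}\label{lem:amp}
Let $\tY$ be generated from the data $Y$ by a Markov kernel that does not depend on $\theta$. Suppose that $(Y,\tY)$ has $\mathrm{RH}(s)$ under every alternative. Let $\widetilde\cE$ be the energy of the problem in which only $\tY$ is observed. Then the problem in which $Y$ is observed has $R\le\widetilde\cE^{-s/(1+s)}$.
\end{lemma}

\begin{proof}
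Let $\widetilde L_\theta$ be the likelihood ratios of $\tY$, and let $f$ be the element of smallest norm in their closed convex hull. Then $\E_Qf(\tY)^2=\widetilde\cE$. The projection theorem in Hilbert space gives $\ip f{\widetilde L_\theta-f}\ge0$, that is,
\[
\E_\theta f(\tY)\ge\widetilde\cE\qquad\text{for every }\theta .
\]
Put $g=f^2/\widetilde\cE$ and $\Lambda=\E[g(\tY)\mid Y]$. Then $\E_Q\Lambda=1$ and $\E_\theta\sqrt{g(\tY)}\ge\widetilde\cE^{1/2}$. By \eqref{eq:rh}, $\E_\theta\Lambda^{-s}\le\widetilde\cE^{-s}$ for every $\theta$.

Let $\alpha=1/(1+s)$ and $\kappa=\widetilde\cE^{-(1-\alpha)}$, and consider the test $\phi=\min\{1,(1-\alpha)\kappa\Lambda\}$. Since $\alpha s=1-\alpha$, the weighted AM--GM inequality gives $(1-\alpha)x+\alpha x^{-s}\ge1$ for $x>0$. Hence $1-\phi\le\alpha(\kappa\Lambda)^{-s}$. Therefore
\[
\E_Q\phi\le(1-\alpha)\kappa,\qquad\E_\theta(1-\phi)\le\alpha(\kappa\widetilde\cE)^{-s}=\alpha\kappa .
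\]
The two bounds add up to $\kappa$.
\end{proof}

The next lemma is a special case of the theory in \cite{MOS}. We include a short proof.

\begin{lemma}\label{lem:rh}
\begin{enumerate}
\item[(i)] If finitely many independent pairs $(Y_i,\tY_i)$ have $\mathrm{RH}(1)$, then so does $((Y_i),(\tY_i))$.
\item[(ii)] If the law of $(Y,\tY)$ is at least half the product of its marginals, then the pair has $\mathrm{RH}(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $\mathrm{RH}(1)$ is equivalent to
\begin{equation}\label{eq:two}
\E\big[u(\tY)^2v(Y)^2\big]\ge\big(\E u(\tY)\big)^2\big(\E v(Y)\big)^2\qquad\text{for all bounded }u,v\ge0 .
\end{equation}
Write $G=\E[u(\tY)^2\mid Y]$. If $\mathrm{RH}(1)$ holds and $\E u>0$, then
\[
(\E v)^2\le\E[v^2G]\,\E[G^{-1}]\le\frac{\E[u^2v^2]}{(\E u)^2}.
\]
Conversely, \eqref{eq:two} with $v=(G+\epsilon)^{-1}$ gives $\E v\ge\E[Gv^2]\ge(\E u)^2(\E v)^2$. Letting $\epsilon\to0$ proves \eqref{eq:rh} for bounded $g=u^2$. Truncation gives the general case.

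For (i), apply \eqref{eq:two} to one pair at a time, conditionally on the others.

For (ii), write the joint law as the average of the product law and another coupling $\nu$ of the same marginals. Normalize $\E u=\E v=1$, and let $\sigma_u,\sigma_v$ be the standard deviations. We have $\E_\nu u^2v^2\ge2\E_\nu uv-1\ge1-2\sigma_u\sigma_v$. Hence
\[
\E u^2v^2\ge\tfrac12(1+\sigma_u^2)(1+\sigma_v^2)+\tfrac12(1-2\sigma_u\sigma_v)\ge1 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:sphere}
Consider the walk on $\mathbb S^2$ that moves at each step by the angle $\vartheta\in(0,1]$ in a uniform direction. After $n\ge8$ steps, its density with respect to the uniform probability measure is at most $C(1+(n\vartheta^2)^{-1})$.
\end{lemma}

\begin{proof}
Let $P_l$ be the Legendre polynomials. The transition operator acts on spherical harmonics of degree $l$ as multiplication by $P_l(\cos\vartheta)$. So the density is at most $\sum_{l\ge0}(2l+1)|P_l(\cos\vartheta)|^n$. Put $L=\pi/(2\vartheta)$.

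By \cite[Section 4.9]{Szego}, $P_l(\cos\vartheta)=\E\cos(\xi\vartheta)$ for a random variable $\xi$ with $|\xi|\le l$. Differentiating twice at $\vartheta=0$ gives $\E\xi^2=l(l+1)/2$. For $l\le L$, the bounds $0\le\cos x\le1-4x^2/\pi^2$ on $[0,\pi/2]$ yield
\[
0\le P_l(\cos\vartheta)\le\exp\big(-l(l+1)\vartheta^2/5\big).
\]
These terms contribute at most $1+C/(n\vartheta^2)$.

For $l>L$, Bernstein's inequality \cite[Theorem 7.3.3]{Szego} gives
\[
|P_l(\cos\vartheta)|^2\le\frac2{\pi l\sin\vartheta}\le\frac1{l\vartheta}=\frac2\pi\cdot\frac Ll .
\]
These terms contribute at most
\[
(2/\pi)^{n/2}\sum_{l>L}(2l+1)(L/l)^4\le CL^2(2/\pi)^{n/2}\le\frac C{n\vartheta^2}.\qedhere
\]
\end{proof}

\subsection{Proofs of Main Results}\label{sec:mainproofs}

\subsubsection{Proofs of the Upper Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $Y$ has mean $b\theta$, then the vector $\tY$ of Section~\ref{sec:proc} has law $N(\theta,I_p)$. Thus $\widetilde\cE=\cE(T)$. The vectors $Y-b\theta$ and $\tY-\theta$ are standard Gaussian with cross-covariance $b^{-1}I_p$. So the pair has $\mathrm{RH}(s)$ with $s=b^2/2-1$. Apply Lemma~\ref{lem:amp}. The test built in its proof is \eqref{eq:test}, and $s/(1+s)=1-2/b^2$.
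\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trailup}]
Let $\mu_0^2=2^8/(c_1\ell_m)$ and $\mu\ge2\mu_0$. Take $r$ as in Lemma~\ref{lem:large}, so that $2^r\ge m/2$. For every prior and large $m$,
\[
\E e^{(\mu/2)^2N}\ge\E(1+\mu_0^2)^N\ge\mu_0^{2(r+1)}\,\E\binom N{r+1}\ge\frac{\mu_0^2\,2^{8r}}{25\,m^4}\ge m^2 .
\]
Hence $\cE(\frac\mu2\Gamma_m)\ge m^2$, and Theorem~\ref{thm:main} with $b=2$ gives $R(\mu\Gamma_m)\le1/m$.
\end{proof}

\subsubsection{Proofs of the Lower Bounds and Detection Boundaries}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $L$ be a convex combination of the $L_\theta$. Then
\[
R\ge\E_Q\min(1,L)=1-\tfrac12\E_Q|L-1|\ge1-\tfrac12\sqrt{\E_QL^2-1}.
\]
Also $\E_Q\min(1,L)\ge\E_Q[L/(1+L)]\ge(1+\E_QL^2)^{-1}$, by Jensen's inequality under the law $L\,dQ$. Take the infimum of $\E_QL^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}]
By Proposition~\ref{prop:lower}, $R(T)\le\frac12$ implies $\cE(T)\ge2$. Conversely, suppose that $\cE(T)\ge2$. For every prior, $\E\ip\theta{\theta'}^d=\|\E\theta^{\otimes d}\|^2\ge0$. Expanding the exponential therefore gives $\cE(\sqrt3T)-1\ge3(\cE(T)-1)\ge3$. By Theorem~\ref{thm:main}, $R(2\sqrt3T)\le\frac12$.

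Applying these two implications to $\lambda T$ proves (i). Applying them to $T_\epsilon$ proves (iii), because $T_{b\epsilon}\subset bT_\epsilon$ for $b\ge1$.

For (ii), fix $\lambda$ and let $\bar L$ be the mixture of the likelihood ratios for $\lambda T$ under the uniform prior. By assumption $\ip{\bar L}{L_\theta}$ does not depend on $\theta\in\lambda T$, so it equals $\|\bar L\|^2$. Every mixture $L$ then satisfies $\|L\|\,\|\bar L\|\ge\ip L{\bar L}=\|\bar L\|^2$. Hence $\cE(\lambda T)=\|\bar L\|^2=\E e^{\lambda^2|S\cap S'|}$, which gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:traillow}]
Put $A=C_1\ell_m$, which exceeds one for large $m$. We prove that $R\ge1-2\mu\sqrt A$. This is trivial unless $\mu^2A\le\frac14$. In that case $x=e^{\mu^2}-1\le2\mu^2$, and Lemma~\ref{lem:small} gives
\[
\cE(\mu\Gamma_m)\le(1+x)\sum_{r\ge0}x^r\,\E\binom{N-1}r\le\frac{1+x}{1-xA}\le1+8\mu^2A .
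\]
Now apply Proposition~\ref{prop:lower}.
\end{proof}

\subsection{Proof of Propositions~\ref{prop:cov} and~\ref{prop:prod}}\label{sec:props}

The lower bounds on $R$ follow from Proposition~\ref{prop:lower}.

\begin{proof}[Proof of Proposition~\ref{prop:cov}]
Replace each observation $Y_i$ by $\tY_i=\sqrt{1/7}\,Y_i+\sqrt{6/7}\,Z_i'$, with independent standard Gaussian $Z_i'$. Its law is $N(0,I_p+M/7)$. In an eigenbasis of $M$, the coordinates of $(Y_i,\tY_i)$ form independent Gaussian pairs. The pair for an eigenvalue $\nu\in(-1,1)$ has squared correlation $(1+\nu)/(7+\nu)\le\frac14$, so it has $\mathrm{RH}(1)$. Apply Lemma~\ref{lem:rh}(i) and then Lemma~\ref{lem:amp} with $s=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:prod}]
Put $\rho=1/(B+1)$. Independently for each $i$, let $\tY_i=Y_i$ with probability $\rho$, and otherwise draw $\tY_i$ from $Q_i$. The likelihood ratio of $\tY_i$ is $1+\rho(L_{\theta,i}-1)$, so $\widetilde\cE=\cE^{(t)}$ with $t=\rho^2$.

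Since $\rho B=1-\rho$, the law of $\tY_i$ under $P_\theta$ is at most $2(1-\rho)Q_i$. The joint law of $(Y_i,\tY_i)$ is at least $(1-\rho)P_{\theta,i}\otimes Q_i$, hence at least half the product of its marginals. Lemmas~\ref{lem:rh} and~\ref{lem:amp} give the upper bound on $R$.

In the i.i.d.\ case, $n_\circ\le n^*$ by Proposition~\ref{prop:lower}. For every prior,
\[
\E(1+t\chi)^n=\sum_d\binom ndt^d\,\E\chi^d,
\]
and $\E\chi^d\ge0$ because $\chi$ is an inner product. If $nt\ge3n_\circ$, then $t(n-j)\ge3(n_\circ-j)$ for all $j\ge0$, so $\binom ndt^d\ge3^d\binom{n_\circ}d$. Thus $\cE^{(t)}\ge4$ at sample size $n$, and $R\le\frac12$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:large}}

In this proof $J=r=\lfloor\log_2(m-1)\rfloor$.

\emph{Step 1: a straight stretch.} For a trail $\gamma$ and $0\le j\le J$, let
\[
M_j=2^{-j}\max_{0\le t\le2^J-2^j}\big(\gamma(t+2^j)-\gamma(t)\big)\in[-1,1].
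\]
Let $j_0$ maximize $M_j+8j/J$. Comparison with $j=J$ gives $j_0\ge3J/4$. Also $M_j\le M_{j_0}+8(j_0-j)/J$ for $j\le j_0$.

Put $K=2^{j_0}$ and $w=M_{j_0}$, and call $(K,w)$ the \emph{label} of $\gamma$. Since $wK$ is an integer in $[-K,K]$, there are at most $5m$ labels. Let the maximum defining $M_{j_0}$ be attained at $t_*$, and set
\[
\delta(t)=\gamma(t_*+t)-\gamma(t_*)-wt,\qquad0\le t\le K .
\]
Then $\delta(0)=\delta(K)=0$. Split an increment of length $k$ according to the binary expansion of $k$. Summing over the positions $j$ of its nonzero digits gives
\begin{equation}\label{eq:oneside}
\delta(t+k)-\delta(t)\le\frac8J\sum_j2^j(j_0-j)\le\psi(k),\qquad\text{where }\ \psi(k)=\frac{8k}J\log_2\frac{8K}k .
\end{equation}
The second inequality uses $j_0-\lfloor\log_2k\rfloor\le\log_2(K/k)+1$ and $\sum_{i\ge0}i2^{-i}=2$.

The function $\psi$ increases on $(0,K]$, and $\psi(k)\ge24k/J$ there. Applying \eqref{eq:oneside} from both ends of $[0,K]$ gives $|\delta|\le\psi(K)=24K/J$. For $k\le K/2$, let $D_t=\delta(t+k)-\delta(t)$ for $0\le t\le K-k$. The sum of the $D_t$ telescopes to $2k$ values of $\pm\delta$, so $\sum_tD_t\ge-48kK/J\ge-2K\psi(k)$. Together with \eqref{eq:oneside}, this yields
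\begin{equation}\label{eq:twoside}
\sum_t|D_t|=2\sum_t\max(D_t,0)-\sum_tD_t\le4K\psi(k).
\end{equation}

\emph{Step 2: a weight on tuples.} Fix a prior $\pi$ and a label $(K,w)$ of probability at least $1/(5m)$. Let $\mathcal K$ be the set of integers in $[J,K/(2J)]$, and put $\sigma=\sum_{k\in\mathcal K}1/\psi(k)$. Since $K\ge2^{3J/4}$, for large $m$ we have
\begin{equation}\label{eq:sigma}
\sigma\ge\int_J^{K/(2J)}\frac{dk}{\psi(k)}=\frac{J\log2}8\,\log\frac{\log_2(8K/J)}{\log_2(16J)}\ge c\,\ell_m .
\end{equation}
Let $\tau=\{(t_i,x_i):0\le i\le r\}$ be a set of lattice points with $t_0<\dots<t_r$, and write $k_i=t_i-t_{i-1}$. Define
\[
W(\tau)=\prod_{i=1}^r\frac{\mathbf 1\{k_i\in\mathcal K\}}{\psi(k_i)}\exp\Big(-\frac{|x_i-x_{i-1}-wk_i|}{\psi(k_i)}\Big).
\]
For $\psi\ge1$ and any real $z$, we have $\sum_{y\in\mathbb Z}e^{-2|y-z|/\psi}\le1+\psi\le2\psi$. There are at most $m^2$ choices for $(t_0,x_0)$. Hence
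\begin{equation}\label{eq:Wsq}
\sum_\tau W(\tau)^2\le m^2(2\sigma)^r .
\end{equation}

Now let $\gamma$ have the label $(K,w)$. Draw $t_0$ uniformly from $\{t_*,\dots,t_*+K/2-1\}$. Independently draw $k_1,\dots,k_r$ from $\mathcal K$ with probabilities $1/(\sigma\psi(k))$. All the resulting times $t_i$ lie in $[t_*,t_*+K]$. Given the $k_i$, each $t_{i-1}$ is uniform on $K/2$ consecutive integers. So \eqref{eq:twoside} gives
\[
\E\,\frac{|\gamma(t_i)-\gamma(t_{i-1})-wk_i|}{\psi(k_i)}\le8 .
\]
By Jensen's inequality,
\begin{equation}\label{eq:Wsum}
\sum_{\tau\subset\gamma}W(\tau)\ge\frac K2\,\sigma^re^{-8r}\ge\sigma^re^{-8r}.
\end{equation}

\emph{Step 3: conclusion.} By the Cauchy--Schwarz inequality, \eqref{eq:Wsq} and \eqref{eq:Wsum},
\[
\E\binom N{r+1}=\sum_\tau\pi(\tau\subset\gamma)^2
\ge\frac{\big(\sum_\tau W(\tau)\,\pi(\tau\subset\gamma)\big)^2}{\sum_\tau W(\tau)^2}
\ge\frac{(e^{-17}\sigma)^r}{25\,m^4}.
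\]
The lemma follows from \eqref{eq:sigma}.\qed

\subsection{Proof of Lemma~\ref{lem:small}}

We return to the notation of Section~\ref{sec:prior}, so $J=\lceil\log_2m\rceil$. Put $h=\lceil\log_2J\rceil$, and assume that $m$ is large enough that $h\ge5$ and $\cos((h+3)\vartheta)\ge\frac12$.

The quantity $\E\binom{N-1}r$ is the sum, over integers $0=t_0<t_1<\dots<t_r<m$, of the probability of
\[
F=\{\gamma(t_i)=\gamma'(t_i)\text{ for all }i\}.
\]
Fix these times and condition on $\gamma'$. Define the \emph{gaps} $G_i=[t_{i-1},t_i)$, with lengths $k_i$ and levels $j_i=\lfloor\log_2k_i\rfloor\le J-1$.

\emph{Step 1: a tree on the gaps.} Write $l\succ i$ if $j_l>j_i$, or if $j_l=j_i$ and $l<i$. The \emph{neighbors} of $i$ are the nearest index $l\succ i$ on its left and the nearest on its right, when they exist. Let $j_i^+$ be the smallest level of a neighbor, with $j_i^+=J$ if there is none. Put $d_i=j_i^+-j_i\ge0$.

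Form the Cartesian tree of the order $\succ$. Its root is the largest index, and its two subtrees are built recursively from the indices on each side. The parent of $i$ is the smaller of its neighbors in the order $\succ$. So $j_i^+$ is the level of the parent, and equals $J$ at the root.

Call $i$ \emph{good} if $j_i\ge h$ and $d_i\ge2h+6$. We shall prove that
\begin{equation}\label{eq:joint}
\Prob(F\mid\gamma')\le\prod_{i=1}^r\frac{16J}{k_i}\ \prod_{i\text{ good}}\frac C{d_i}.
\end{equation}

\emph{Step 2: the field $u$.} On $F$ we have $|X(t_i)-\gamma'(t_i)|\le1$ for all $i$. So the average of $v$ over $G_i$ lies in a fixed interval of length $4/k_i$. Choose an interval $I_i\subset G_i$ of grid $0$ with $|I_i|>k_i/4$. The variable $U_{I_i}$ enters the average over $G_i$ with a coefficient in $[1/(4J),1/J]$, and it enters no other gap.

Let $\zeta_i$ be the average of $v-u$ over $G_i$. Condition on everything except $U_{I_1},\dots,U_{I_r}$. The $r$ constraints are then independent, and the $i$th has probability at most $16J/k_i$. This probability is zero unless
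\[
|\zeta_i-y_i|\le\frac1{2J}+\frac2{k_i},
\]
where $y_i$ depends only on $\gamma'$ and the remaining variables $U_I$. For good $i$ we have $k_i\ge J$, so the right side is at most $3/J$.

For good $i$, define $\hat\zeta_i$ like $\zeta_i$, after replacing each field $\omega^a$ by its averages over the intervals of level $j_i-h$ in grid $a$. In each grid at most two such intervals meet $G_i$ without being contained in it. Hence $|\hat\zeta_i-\zeta_i|\le2\cdot2^{j_i-h}/k_i\le2/J$. By \eqref{eq:mean}, $\hat\zeta_i$ depends only on the vectors $\omega_I$ for intervals $I$ of level $j_i-h$ that meet $G_i$.

To prove \eqref{eq:joint}, it now suffices to show, for arbitrary fixed numbers $y_i$, that the events
\[
F_i=\{|\hat\zeta_i-y_i|\le5/J\},\qquad i\text{ good},
\]
have joint probability at most $\prod_{i\text{ good}}(C/d_i)$.

\emph{Step 3: the sphere fields.} Fix a good $i$. Since $k_i<2^{j_i+3}/3$, one of the two grids has an interval $I_*\supset G_i$ of level $j_i+3$. Let $I^*$ be its ancestor of level $j_i^+-h$. Let $\mathcal F$ be generated by the whole field of the other grid, together with the vectors $\omega_I$ of this grid for all $I$ that are not proper descendants of $I^*$.

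We claim that $F_l\in\mathcal F$ for every good $l\succ i$. If $l$ is a neighbor of $i$, then $\hat\zeta_l$ involves only intervals of level $j_l-h\ge j_i^+-h$, and these are not proper descendants of $I^*$. Otherwise the gap of a neighbor, of length at least $2^{j_i^+}$, lies between $G_l$ and $G_i$. Then $I^*$ does not meet $G_l$, and neither does any of its descendants. This proves the claim.

Given $\mathcal F$, the vector $\omega_{I_*}$ is obtained from $\omega_{I^*}$ by $n=d_i-h-3$ steps of the walk in Lemma~\ref{lem:sphere}. Here $8\le d_i/2\le n\le J$ and $\vartheta^2\ge1/J$. So the conditional density of $\omega_{I_*}$ is at most $CJ/d_i$.

Write $\hat\zeta_i=\frac14\ip ez+\zeta'$. Here $\zeta'$ is the $\mathcal F$-measurable contribution of the other grid. The vector $z$ is $(\cos\vartheta)^{j_i-h}$ times a fixed convex combination of vectors $\omega_I$, taken over descendants $I$ of $I_*$ of level $j_i-h$. Each of them is within the angle $(h+3)\vartheta$ of $\omega_{I_*}$. By \eqref{eq:mean},
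\[
\|z\|\ge\ip z{\omega_{I_*}}\ge\tfrac14 .
\]

The conditional law of $z$ given $\mathcal F$ and $\omega_{I_*}$ depends only on $\omega_{I_*}$, and it is equivariant under rotations. Therefore $\|z\|$ is independent of $(\mathcal F,\omega_{I_*})$. Moreover, given $\|z\|$, the Markov kernel from $\omega_{I_*}$ to $z/\|z\|$ preserves the uniform measure. It follows that, given $\mathcal F$ and $\|z\|$, the direction $z/\|z\|$ also has density at most $CJ/d_i$.

Under the uniform measure on $\mathbb S^2$, the coordinate $\ip e\cdot$ is uniform on $[-1,1]$. The event $F_i$ confines $\ip e{z/\|z\|}$ to an interval of length at most $160/J$. Hence
\[
\Prob(F_i\mid\mathcal F)\le C/d_i .
\]
Treating the good indices in decreasing order for $\succ$ and multiplying these bounds proves \eqref{eq:joint}.

\emph{Step 4: summation.} The numbers $d_i$ and the set of good indices depend only on $(j_1,\dots,j_r)$. Also $\sum_{k=2^j}^{2^{j+1}-1}1/k\le1$. Summing \eqref{eq:joint} over the lengths $k_i$ gives
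\[
\E\binom{N-1}r\le(16J)^r\sum_{j_1,\dots,j_r}\ \prod_{i=1}^r\beta(j_i,j_i^+),
\]
where $\beta(j,j^+)=C/(j^+-j)$ if $j\ge h$ and $j^+-j\ge2h+6$, and $\beta(j,j^+)=1$ otherwise. For every $j^+\le J$,
\[
\sum_{j=0}^{j^+}\beta(j,j^+)\le h+(2h+6)+C\sum_{d=1}^J\frac1d\le C\log J .
\]
There are at most $4^r$ binary trees with $r$ nodes. For each tree, sum over the levels from the leaves up to the root. Each node contributes a factor of at most $C\log J$. Thus $\E\binom{N-1}r\le(CJ\log J)^r$, which proves the lemma.\qed

\begin{thebibliography}{99}\small
\bibitem{ABDL} L. Addario-Berry, N. Broutin, L. Devroye and G. Lugosi. On combinatorial testing problems. \emph{Ann. Statist.} 38, 2010.
\bibitem{ACHZ} E. Arias-Castro, E. J. Cand\`es, H. Helgason and O. Zeitouni. Searching for a trail of evidence in a maze. \emph{Ann. Statist.} 36, 2008.
\bibitem{BMVVX} J. Banks, C. Moore, R. Vershynin, N. Verzelen and J. Xu. Information-theoretic bounds and phase transitions in clustering, sparse PCA, and submatrix localization. \emph{IEEE Trans. Inform. Theory} 64, 2018.
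\bibitem{Baraud} Y. Baraud. Non-asymptotic minimax rates of testing in signal detection. \emph{Bernoulli} 8, 2002.
\bibitem{BPP} I. Benjamini, R. Pemantle and Y. Peres. Unpredictable paths and percolation. \emph{Ann. Probab.} 26, 1998.
\bibitem{BR} Q. Berthet and P. Rigollet. Optimal detection of sparse principal components in high dimension. \emph{Ann. Statist.} 41, 2013.
\bibitem{Borell} C. Borell. Positivity improving operators and hypercontractivity. \emph{Math. Z.} 180, 1982.
\bibitem{CMW} T. Cai, Z. Ma and Y. Wu. Optimal estimation and rank detection for sparse spiked covariance matrices. \emph{Probab. Theory Related Fields} 161, 2015.
\bibitem{CZ} S. Chatterjee and O. Zeitouni. Thresholds for detecting an anomalous path from noisy environments. \emph{Ann. Appl. Probab.} 28, 2018.
\bibitem{EH} D. Elimelech and W. Huleihel. Detecting arbitrary planted subgraphs in random graphs. \emph{Conference on Learning Theory}, 2025.
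\bibitem{HM} O. H\"aggstr\"om and E. Mossel. Nearest-neighbor walks with low predictability profile and percolation in $2+\varepsilon$ dimensions. \emph{Ann. Probab.} 26, 1998.
\bibitem{Hoffman} C. Hoffman. Unpredictable nearest neighbor processes. \emph{Ann. Probab.} 26, 1998.
\bibitem{IS} Yu. I. Ingster and I. A. Suslina. \emph{Nonparametric Goodness-of-Fit Testing Under Gaussian Models}. Springer, 2003.
\bibitem{KWB} D. Kunisky, A. S. Wein and A. S. Bandeira. Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. arXiv:1907.11636, 2019.
\bibitem{LvHV} J. Liu, R. van Handel and S. Verd\'u. Second-order converses via reverse hypercontractivity. \emph{Math. Stat. Learn.} 2, 2020.
\bibitem{Lyons} R. Lyons. Random walks, capacity and percolation on trees. \emph{Ann. Probab.} 20, 1992.
\bibitem{MOS} E. Mossel, K. Oleszkiewicz and A. Sen. On reverse hypercontractivity. \emph{Geom. Funct. Anal.} 23, 2013.
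\bibitem{Neykov} M. Neykov. Signal detection with quadratically convex orthosymmetric constraints. Preprint, 2023.
\bibitem{PWBM} A. Perry, A. S. Wein, A. S. Bandeira and A. Moitra. Optimality and sub-optimality of PCA I: spiked random matrix models. \emph{Ann. Statist.} 46, 2018.
\bibitem{Szego} G. Szeg\H{o}. \emph{Orthogonal Polynomials}, 4th edition. American Mathematical Society, 1975.
\bibitem{WWG} Y. Wei, M. J. Wainwright and A. Guntuboyina. The geometry of hypothesis testing over convex cones: generalized likelihood ratio tests and minimax radii. \emph{Ann. Statist.} 47, 2019.
\end{thebibliography}

\end{document}
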